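\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\def\PP{{\mathbb P}}
\def\CC{{\mathbb C}}
\def\DD{{\mathbb D}}
\def\cH{{\mathcal H}}
\def\cU{{\mathcal U}}
\def\cP{{\mathcal P}}
\def\cN{{\mathcal N}}
\def\cB{{\mathcal B}}
\def\cE{{\mathcal E}}
\def\vep{\varepsilon}
\def\dist{\operatorname{dist}}
\def\vol{\operatorname{vol}}

\title[Robust equality of Julia sets]{Robust equality of Julia sets for endomorphisms of $\PP^k$: large degree and new examples}
\author{Claude}
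\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a holomorphic endomorphism of $\PP^k$, $k\ge 2$, of degree $d$. Let $J$ be its Julia set and $J^*\subset J$ the support of its equilibrium measure. We prove that $J=J^*$ on an open set of endomorphisms whose complement has volume $O(d^{-b})$ for every $b>0$, and that the maps in this set have no periodic subvarieties other than points and $\PP^k$. In particular, their repelling cycles are dense in $J$ and all their infinite orbits are Zariski dense.

As an application we obtain open sets of endomorphisms for which $J=J^*\neq\PP^k$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the Julia sets of holomorphic endomorphisms of complex projective space, and the subvarieties that these maps leave invariant. Let $\cH_d$ be the space of holomorphic maps $f:\PP^k\to\PP^k$ of algebraic degree $d\geq 2$. The \emph{Fatou set} of $f$ is the largest open set on which the iterates form a normal family, and the \emph{Julia set} $J$ is its complement. We call a property \emph{robust} if it holds on a non-empty open subset of $\cH_d$.

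For $k=1$, the Julia set is also the closure of the repelling cycles and the support of the measure of maximal entropy. In higher dimension these descriptions come apart. The work of Hubbard and Papadopol \cite{HP}, Forn\ae ss and Sibony \cite{FS1} and Ueda \cite{U} identifies $J$ with the support of the Green current $T$. The \emph{equilibrium measure} $\mu=T^k$ lives on a subset $J^*\subset J$, the \emph{small Julia set}, and it is in $J^*$ that Briend and Duval \cite{BD1} proved the density of repelling cycles. For the map $[Z_0^d:\dots:Z_k^d]$ and all its small perturbations, $J^*$ is much smaller than $J$.

Describing the dynamics on $J\setminus J^*$ is a basic problem of the theory, which goes back to \cite{FS1}. Bedford and Jonsson \cite{BJ} treated the basin of infinity of polynomial maps, and De Th\'elin \cite{DT} and Ji \cite{Ji} treated post-critically finite maps of $\PP^2$. Dujardin proved that almost every point of $J\setminus J^*$ has non-expanded directions \cite{Du1}, and that in general these directions do not integrate to a laminar structure \cite{Du2}. The inequality $J^*\neq J$ is commonly described as the typical situation; see the introductions of \cite{Du2,Du3}.

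The known cases of equality are indeed special. There are maps with $J^*=\PP^k$, such as Latt\`es maps. There are also examples on $\PP^2$, due to Forn\ae ss and Sibony \cite{FS2} and recalled in \cite{DS}, with $J=J^*$ and an attracting fixed point. They rely on an invariant line contained in $J^*$, which a general perturbation destroys. The closest robust result is due to Taflin \cite{T}, who found an open set of maps of $\PP^2$ for which $J^*$ contains the stable manifolds of a saddle set.

As for invariant subvarieties, Fakhruddin \cite{Fa} proved that a map with algebraically independent coefficients has no periodic subvariety other than points and $\PP^k$. This discards countably many hypersurfaces of $\cH_d$, whose union is dense. Gauthier, Taflin and Vigny \cite{GTV} constructed open sets in which one particular subvariety, the critical set, is never preperiodic.

To our knowledge, two questions have remained open in every dimension $k\ge2$ and every degree. Can the equality $J=J^*$ be robust? Can the absence of non-trivial periodic subvarieties be robust? We answer both in the affirmative. In large degree, both properties hold for an overwhelming majority of maps.

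\subsection{Statement of the main results}
The space $\cH_d$ is a Zariski open subset of a projective space. We denote by $\vol$ the Fubini--Study probability measure on it that comes from the unitarily invariant norm on polynomials (Section~\ref{ss.random}). Throughout the paper $k\geq 2$ is fixed.

\begin{main}\label{m.julia}
There are open sets $\cU_d\subset\cH_d$ such that
$$\vol(\cH_d\setminus\cU_d)=O(d^{-b})\quad\text{for every } b>0,$$
and $J=J^*$ for every $f\in\cU_d$.
\end{main}

\begin{main}\label{m.subvar}
The sets $\cU_d$ can be chosen so that, in addition, for $f\in\cU_d$ every algebraic set $X\neq\PP^k$ with $f(X)\subset X$ is finite.
\end{main}

For these maps one recovers the basic theorems of Fatou and Julia.

\begin{corollary}\label{c.main}
Let $f\in\cU_d$.
\begin{itemize}
\item[(a)] Repelling periodic points are dense in $J$.
\item[(b)] The iterates of any open set that meets $J$ cover all but finitely many points of $\PP^k$. Hence $J$ is either $\PP^k$ or nowhere dense.
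\item[(c)] An open set $W\ne\PP^k$ with $f(\overline W)\subset W$ lies in the Fatou set.
\item[(d)] Every point is preperiodic or has a Zariski dense orbit.
\end{itemize}
\end{corollary}

\begin{remark}
The sets $\cU_d$ cannot be dense, because $J\neq J^*$ near the power map. Since they are open, for large $d$ they contain maps defined over $\mathbb Q(i)$, to which \cite{Fa} does not apply.
\end{remark}

\subsection{Structure of the proofs}
The proof of Theorem~\ref{m.julia} has two steps:
\begin{enumerate}
\item[(a)] near any point of $J$, some iterate stretches a small holomorphic disc to a disc of definite size;
\item[(b)] every disc of that size meets $J^*$.
\end{enumerate}
Step (a) is Brody's reparametrization argument \cite{Br}. Step (b) amounts to the Kobayashi hyperbolicity of the complement of $J^*$, which is also the route taken in \cite{FS2}. We obtain it from an expanding compact set $K\subset J^*$ which is a blender in the sense of Bonatti and D\'iaz \cite{BoD}. Blenders have been used for endomorphisms of $\PP^k$ by Dujardin \cite{Du3}, Taflin \cite{T} and Biebler \cite{Bi}. Theirs meet discs that lie in a prescribed region and point in suitable directions. Ours has to meet discs in every position and every direction.

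The obstacle is the critical set, since a disc that runs along it need not be expanded. We work at the scale $d^{-1/2}$, familiar from \cite{Do,BSZ}. At this scale a disc of definite size is almost straight, while the critical set of a typical map is too curved to follow any line for long. Each disc therefore has small pieces, away from the critical set, that $f$ stretches to full size again.

For Theorem~\ref{m.subvar} we show that two discs centered at different non-degenerate points cannot be sent onto the same germ. An invariant subvariety that contains $N$ essentially disjoint discs then contains $2N$ of them, which is incompatible with its finite volume. This is a variant of the classical argument showing that a compact space with a positively expansive homeomorphism is finite.

\subsection{New examples}
The estimate of Theorem~\ref{m.julia} is strong enough to survive conditioning on a rare event.

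\begin{main}\label{m.example}
There is $c>0$ such that, for all large $d$, the maps in $\cU_d$ with an attracting fixed point form an open set of volume at least $c\,d^{-2k(k+2)}$. For these maps $J=J^*$ is nowhere dense.
\end{main}

Thus most maps of large degree with a non-empty Fatou set satisfy $J=J^*$. Our arguments give nothing in small degree, and they do not decide whether the Fatou set of a typical map is empty. We expect the following.

\begin{conjecture}
For all $k\ge 2$ and $d\ge 2$, the property $J=J^*\ne\PP^k$ holds on a non-empty open subset of $\cH_d$.
\end{conjecture}

\subsection{Structure of the paper}
Section~\ref{s.prelim} collects the background. In Section~\ref{s.typical} we introduce two open conditions and show that they hold with high probability. The blender is constructed in Section~\ref{s.blender}. Theorems~\ref{m.julia}, \ref{m.subvar} and \ref{m.example} are proved in Sections~\ref{s.julia}, \ref{s.subvar} and \ref{s.examples}. The Appendix contains an interpolation lemma.

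\section{Preliminaries}\label{s.prelim}

\subsection{Charts}
We write $B^p(s)$ for the open ball of radius $s$ about $0$ in $\CC^p$, and $B(s)=B^k(s)$. We give $\PP^k$ the Fubini--Study metric of diameter $\pi/2$. A unitary matrix $U$ of size $k+1$ defines a chart
$$\chi_U:\CC^k\to\PP^k,\qquad \chi_U(z)=[U(1,z)],$$
centered at $x_U=\chi_U(0)$. One has
$$\dist(x_U,\chi_U(z))=\arctan|z|,\qquad \frac{|v|}{1+|z|^2}\le\|D\chi_U(z)v\|\le |v|.$$
We fix a $d^{-2}$-dense subset $\cN$ of the unitary group, for the operator norm, with $O(d^{2(k+1)^2})$ elements. If $\|U-\hat U\|\le d^{-2}$, then $\dist(\chi_U(z),\chi_{\hat U}(z))\le 2d^{-2}$ for all $z$.

\subsection{The equilibrium measure}
Let $f=[F]\in\cH_d$, where $F:\CC^{k+1}\to\CC^{k+1}$ is homogeneous of degree $d$. For unit vectors $Z$ put $v([Z])=\log\|F(Z)\|$, and let
\begin{equation}\label{e.green}
g=\sum_{n\ge0}d^{-n-1}\,v\circ f^n .
\end{equation}
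We use the following facts. For the first three see \cite{DS}.
\begin{itemize}
\item[(F1)] In each chart, $u(z)=\frac12\log(1+|z|^2)+g(\chi_U(z))$ is continuous and plurisubharmonic, and $\mu=(dd^cu)^k$. The support $J^*$ of $\mu$ satisfies $f^{-1}(J^*)=J^*\subset J$.
\item[(F2)] Repelling periodic points are dense in $J^*$ \cite{BD1}.
\item[(F3)] There is a totally invariant algebraic set $\cE\neq\PP^k$ such that $d^{-kn}(f^n)^*\delta_a\to\mu$ for every $a\notin\cE$ \cite{BD2,DS}.
\item[(F4)] If $u$ is continuous and plurisubharmonic near a closed ball, and $(dd^cu)^k=0$ in the ball, then the minimum of $u$ on the ball is attained on its boundary \cite{BT}.
\end{itemize}

\subsection{Random polynomials}\label{ss.random}
Let $\cP_d$ be the space of homogeneous polynomials of degree $d$ in $Z_0,\dots,Z_k$, with the Hermitian norm for which the monomials $\binom d\alpha^{1/2}Z^\alpha$ are orthonormal. This norm is unitarily invariant. If $\sigma$ is the uniform probability on the unit sphere, then
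\begin{equation}\label{e.sup}
\max_{\|Z\|=1}|S(Z)|^2\le\|S\|^2=\binom{d+k}{k}\int|S|^2\,d\sigma,\qquad S\in\cP_d.
\end{equation}
Probabilities refer to $F=(F_0,\dots,F_k)$, where the $F_j$ are independent standard complex Gaussian vectors in $\cP_d$. The law of $[F]$ is the measure $\vol$. The law of $F$ is invariant under composition with unitary matrices on either side, and $F(Z)$ is a standard Gaussian vector for every unit vector $Z$.

For $S\in\cP_d$ we write $S_U(w)=S(U(1,w/\sqrt d))$, $w\in\CC^k$. Likewise
$$G_U(w)=F\big(U(1,w/\sqrt d)\big).$$
The Taylor coefficients of $G_U$ at $0$ of order at most one are independent standard Gaussians. The next lemma is proved in the Appendix.

\begin{lemma}\label{l.interp}
Given $m,r\ge1$, there is $C=C(k,m,r)$ with the following property. Let $d\ge C$ and $0<\kappa\le1$, and suppose that the points $x_{U_1},\dots,x_{U_m}$ are at mutual distances at least $\kappa/\sqrt d$. Let $S$ be a standard Gaussian vector in $\cP_d$. Then the Taylor coefficients at $0$ of order at most $r$ of $S_{U_1},\dots,S_{U_m}$ form a Gaussian vector whose covariance matrix $\Sigma$ satisfies $C^{-1}\kappa^{C}\le\Sigma\le C$.
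\end{lemma}

\section{Typical maps of large degree}\label{s.typical}

Fix an integer $m\geq1$ and a number $0<\vep\le 1/(100(k+3))$. Set
$$\eta=d^{-\vep},\qquad \Lambda=d^{(k+3)\vep},\qquad \rho=\Lambda^{-6},\qquad \delta=\Lambda^{-7}.$$
Then $\Lambda\to\infty$, $\Lambda\le d^{1/100}$ and $\eta\ge 1/\Lambda$. From now on $d$ is large in terms of $k$, $\vep$ and $m$. The letters $C$ and $c$ denote positive constants that do not depend on $d$ or $F$.

We measure the distance from degeneracy by the function
$$\Delta([Z])=d^{-1-k/2}\,|\det DF(Z)|,\qquad \|Z\|=1.$$
Let $M_U(w)$ be the square matrix with columns $G_U(w),\partial_1G_U(w),\dots,\partial_kG_U(w)$. Euler's identity gives
\begin{equation}\label{e.Delta}
\Delta\big(\chi_U(w/\sqrt d)\big)=|\det M_U(w)|\,\big(1+|w|^2/d\big)^{-(k+1)(d-1)/2}.
\end{equation}

\begin{definition}
Let $e_1$ be the first basis vector of $\CC^k$. We say that $F$ is \emph{admissible} if
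\begin{itemize}
\item[(T1)] $e^{-\sqrt d}<\|F(Z)\|<d^{\vep}$ for every unit vector $Z$;
\item[(T2)] $\max_{1\le j\le m}\Delta\big(\chi_U(je_1/\sqrt d)\big)>3\eta$ for every unitary $U$.
\end{itemize}
\end{definition}

Both conditions are open in $F$, by compactness, and (T1) implies $[F]\in\cH_d$. Condition (T2) says that the critical set does not stay close to $m$ consecutive points of any line.

\begin{lemma}\label{l.bounds}
Suppose that $\|F\|\le d^\vep$ on the unit sphere. Then:
\begin{itemize}
\item[(a)] every $G_U$, with its derivatives of order at most two, is bounded by $Cd^\vep$ on $B(1)$;
\item[(b)] $\Delta$ is $\Lambda\sqrt d$-Lipschitz on $\PP^k$;
\item[(c)] if $U,V,\hat U,\hat V$ are unitary, with $\|U-\hat U\|\le d^{-2}$ and $\|V-\hat V\|\le d^{-2}$, then $\|V^{-1}G_U-\hat V^{-1}G_{\hat U}\|\le Cd^{\vep-1}$ on $B(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
By homogeneity, $\|G_U(w)\|\le d^\vep e^{|w|^2/2}$. Cauchy's estimates on $B(2)$ give (a). By (a) and \eqref{e.Delta},
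$$|\Delta(\chi_U(w/\sqrt d))-\Delta(x_U)|\le Cd^{(k+1)\vep}|w|\qquad\text{for }|w|<1.$$
This holds for every $U$, and (b) follows. Finally, $\|F\|\le e^2d^\vep$ on the ball of radius $1+2/d$ in $\CC^{k+1}$. Hence $\|DF\|\le Cd^{1+\vep}$ on the ball of radius $1+1/d$, which gives (c).
\end{proof}

\begin{proposition}\label{p.admissible}
Let $b>0$ and suppose that $m\vep\ge b+2(k+1)^2$. Then $F$ is admissible with probability $1-O(d^{-b})$.
\end{proposition}

\begin{proof}
Applying \eqref{e.sup} to $F_j^q\in\cP_{qd}$, we get
$$\mathbb E\max_{\|Z\|=1}|F_j(Z)|^{2q}\le q!\binom{qd+k}{k}.$$
By Markov's inequality, the upper bound in (T1) fails with probability $O(d^{k-2q\vep})$, for every fixed $q$. It remains to bound the probability that this upper bound holds and one of the other requirements fails.

Put $\tau=e^{-\sqrt d}$, and suppose that $\|G_U(0)\|\le\tau$ for some $U$. By Lemma~\ref{l.bounds}(a), $\|G_U(w)\|\le2\tau$ for $|w|\le\tau/d$. So the set of unit vectors $Z$ with $\|F(Z)\|\le 2\tau$ has $\sigma$-measure at least $c(\tau d^{-3/2})^{2k}$. The expected measure of this set is at most $(2\tau)^{2k+2}$. Hence this event has probability $O(\tau^2d^{3k})$.

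We turn to (T2). Fix $U$, and choose $U_j$ with $x_{U_j}=\chi_U(je_1/\sqrt d)$. These $m$ points are at mutual distances at least $1/(2\sqrt d)$, and $\Delta(x_{U_j})=|\det M_{U_j}(0)|$. By Lemma~\ref{l.interp}, the joint density of the entries of the matrices $M_{U_j}(0)$ is at most a constant times the density of independent centered Gaussians of variance $C$.

The modulus of the determinant of a standard Gaussian matrix is distributed as a product of the norms of independent standard Gaussian vectors in $\CC,\CC^2,\dots,\CC^{k+1}$. Its inverse therefore has finite expectation, and the determinant has modulus at most $t$ with probability $O(t)$. It follows that
$$\operatorname{Prob}\big(\Delta(x_{U_j})\le4\eta\ \text{ for } 1\le j\le m\big)=O(\eta^m).$$
If (T2) fails for some $U$, then by Lemma~\ref{l.bounds}(b) this event occurs for the nearest element of $\cN$. The total probability is $O(d^{2(k+1)^2-m\vep})$.
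\end{proof}

\begin{lemma}\label{l.dense}
If $F$ satisfies {\rm (T1)}, then every point of $\PP^k$ is at distance at most $d^{-1/5}$ from $J^*$.
\end{lemma}

\begin{proof}
By \eqref{e.green}, $|g|\le\sqrt d/(d-1)\le 2d^{-1/2}$. Let $s=d^{-1/5}$, and suppose that $\chi_U(B(s))$ is disjoint from $J^*$. By (F1) and (F4), $u(0)\ge\min_{|z|=s}u(z)$. Thus $\frac12\log(1+s^2)\le 4d^{-1/2}$, which is false for large $d$.
\end{proof}

\section{A blender for all discs}\label{s.blender}

In this section $F$ is admissible and $f=[F]$. Condition (T2) is used only from Section~\ref{ss.doubling} on.

\subsection{Regular points}
We call $x$ \emph{regular} if $\Delta(x)\ge\eta$, and we define the compact set
$$K=\{x:\ f^n(x)\text{ is regular for all }n\ge0\}.$$
Given unitary matrices $U,V$ with $f(x_U)=x_V$, write
\begin{equation}\label{e.h}
H=(H_0,\dots,H_k)=V^{-1}G_U,\qquad h=(H_1,\dots,H_k)/H_0 .
\end{equation}
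Then $h(0)=0$ and $f(\chi_U(w/\sqrt d))=\chi_V(h(w))$.

\begin{lemma}\label{l.regular}
Suppose that $x_U$ is regular. Then:
\begin{itemize}
\item[(a)] $|H_0|\ge1/\Lambda$ and $|h|\le1$ on $B(1/\Lambda)$;
\item[(b)] $\|Dh(0)^{\pm1}\|\le\Lambda$, and $|h(w)-Dh(0)w|\le2\Lambda^2|w|^2$ on $B(1/\Lambda)$;
\item[(c)] $|h(w)-h(w')|\ge|w-w'|/(2\Lambda)$ on $B(\Lambda^{-4})$, and $h(B(\Lambda^{-4}))\supset B(\Lambda^{-5}/2)$.
\end{itemize}
\end{lemma}

\begin{proof}
The matrix $M=V^{-1}M_U(0)$ satisfies $\|M\|\le Cd^\vep$ and $|\det M|\ge d^{-\vep}$. Hence $\|M^{-1}\|\le Cd^{(k+1)\vep}$. Its first column is $(H_0(0),0,\dots,0)$, so $|H_0(0)|\ge cd^{-(k+1)\vep}$. On $B(1/\Lambda)$ we have
$$\|H(w)-H(0)\|\le Cd^{-(k+2)\vep}\le |H_0(0)|/2,$$
and this proves (a).

Let $M'$ be the lower right $k\times k$ block of $M$. Then $Dh(0)=M'/H_0(0)$, and $(M')^{-1}$ is a block of $M^{-1}$. So $\|Dh(0)^{-1}\|\le Cd^{(k+2)\vep}\le\Lambda$. The other inequalities in (b) follow from (a) and the Schwarz lemma.

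On $B(1/(2\Lambda))$, Cauchy's estimate gives $\|Dh\|\le2\Lambda$, and the Schwarz lemma then gives $\|Dh(w)-Dh(0)\|\le6\Lambda^2|w|$. Therefore $\|Dh(0)^{-1}Dh(w)-\mathrm{Id}\|\le1/2$ on $B(\Lambda^{-4})$, which implies (c).
\end{proof}

\begin{corollary}\label{c.K}
$K\subset J^*$.
\end{corollary}

\begin{proof}
Let $x=x_U$ be regular, and let $y\in J^*$ be nearest to $f(x)=x_V$, at distance $D$. By Lemma~\ref{l.dense}, $D\le d^{-1/5}\le\rho$. So $y=\chi_V(z)$ with $|z|\le 2D<\Lambda^{-5}/2$. By Lemma~\ref{l.regular}(c), $y$ has a preimage at distance at most $4\Lambda D/\sqrt d\le D/2$ from $x$. This preimage lies in $J^*$, so
$$\dist(x,J^*)\le\tfrac12\dist(f(x),J^*).$$
For $x\in K$ we iterate this inequality and obtain $\dist(x,J^*)=0$.
\end{proof}

\subsection{Discs}
\begin{definition}
Let $1\le p\le k-1$ and $0<s\le\rho$. A \emph{$p$-disc of size $s$} is a holomorphic map $\phi:B^p(s)\to\PP^k$ such that $D\phi(0)$ is an isometric embedding and $\dist(\phi(t),\phi(0))\le2s$ for all $t$. Its \emph{center} is $\phi(0)$.
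\end{definition}

Let $\iota:\CC^p\to\CC^k$ be the standard inclusion. Given $\phi$, we can choose $U$ so that $\phi=\chi_U\circ\psi$, with $\psi(0)=0$ and $D\psi(0)=\iota$. We then call $U$ \emph{adapted} to $\phi$. Since $|\psi|\le\tan 2s\le3s$, the Schwarz lemma and Cauchy's estimate give
\begin{equation}\label{e.flat}
|\psi(t)-\iota t|\le\frac{4|t|^2}{s}\quad(|t|<s),\qquad
\|D\psi(t)-\iota\|\le\frac{16|t|}{s}\quad(|t|<s/2).
\end{equation}

\begin{lemma}\label{l.recenter}
Let $\phi$ be a $p$-disc of size $\rho$. Then $\phi$ is an embedding on $B^p(3\delta)$, and the singular values of $D\phi$ on this ball lie in $[0.9,1.1]$. For each $t_0\in B^p(\delta)$ there is an invertible linear map $A_0$, with $\|A_0\|\le2$, such that $t\mapsto\phi(t_0+A_0t)$ is a $p$-disc of size $\delta$.
\end{lemma}

\begin{proof}
On $B^p(3\delta)$ we have $\|D\psi-\iota\|\le48/\Lambda$ and $|\psi|\le3\rho$. This gives the first assertion. Choose $A_0$ so that $D\phi(t_0)A_0$ is isometric. Then $\|A_0\|\le1/0.9$, and the new map is $2$-Lipschitz on $B^p(\delta)$.
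\end{proof}

\begin{lemma}\label{l.growth}
Let $\phi$ be a $p$-disc of size $s$ with regular center, and let $s'=\min(\Lambda s,\rho)$. There is an invertible linear map $A$, with $\|A\|\le\Lambda/\sqrt d$, such that $f\circ\phi\circ A$ is a $p$-disc of size $s'$.
\end{lemma}

\begin{proof}
Let $U$ be adapted to $\phi$, and let $h$ be as in \eqref{e.h}. By Lemma~\ref{l.regular}(b), there is $A$ of norm at most $\Lambda/\sqrt d$ such that $\sqrt d\,Dh(0)\,\iota A$ is isometric.

Let $|t|<s'$. Then $|At|<s$. Put $w=\sqrt d\,\psi(At)$, so that $f(\phi(At))=\chi_V(h(w))$. By \eqref{e.flat},
$$|w-\sqrt d\,\iota At|\le 4\Lambda^3s'/\sqrt d,\qquad\text{and hence}\qquad |w|\le2\Lambda s'<1/\Lambda .$$
Using Lemma~\ref{l.regular}(b) again, we get
$$|h(w)|\le|t|+4\Lambda^4s'/\sqrt d+8\Lambda^4(s')^2\le 2s'.\qedhere$$
\end{proof}

\subsection{Doubling of discs}\label{ss.doubling}

\begin{proposition}\label{p.doubling}
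Let $\phi$ be a $p$-disc of size $\rho$. There are two invertible affine contractions $\alpha_1,\alpha_2$ of $\CC^p$, with Lipschitz constants at most $1/2$, such that:
\begin{itemize}
\item[(a)] the sets $\alpha_i(\overline{B^p(\rho)})$ are disjoint and contained in $B^p(\delta)$;
\item[(b)] their images under $\phi$ consist of regular points;
\item[(c)] each $f\circ\phi\circ\alpha_i$ is a $p$-disc of size $\rho$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $U$ be adapted to $\phi$. Apply (T2) to $U$ and to $U\cdot\operatorname{diag}(1,-1,\dots,-1)$. We obtain $j_1,j_2\in\{1,\dots,m\}$ such that the points $t_1=j_1e_1/\sqrt d$ and $t_2=-j_2e_1/\sqrt d$ of $\CC^p$ satisfy $\Delta(\chi_U(\iota t_i))>3\eta$.

By \eqref{e.flat}, $|\psi(t_i)-\iota t_i|\le4m^2/(\rho d)$. Lemma~\ref{l.bounds}(b) gives
$$\Delta(\phi(t_i))\ge3\eta-4m^2\Lambda^7/\sqrt d\ge2\eta .$$
Apply Lemma~\ref{l.recenter} at $t_i$, and then Lemma~\ref{l.growth} with $s=\delta$. This yields maps $\alpha_i(t)=t_i+A_0At$ that satisfy (c), with $\|A_0A\|\le2\Lambda/\sqrt d$.

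The set $\alpha_i(\overline{B^p(\rho)})$ lies within $2\Lambda^{-5}/\sqrt d$ of $t_i$. Since $|t_1-t_2|\ge2/\sqrt d$ and $(m+1)/\sqrt d<\delta$, we get (a). On this set $\Delta\circ\phi$ differs from $\Delta(\phi(t_i))$ by at most $4\Lambda^{-4}\le\eta$, which gives (b).
\end{proof}

\begin{corollary}\label{c.meets}
The image of any $p$-disc of size $\rho$ contains infinitely many points of $K$.
\end{corollary}

\begin{proof}
Let $\phi_0$ be the given disc. Define $\phi_{n+1}=f\circ\phi_n\circ\beta_n$, where $\beta_n$ is either of the two maps that Proposition~\ref{p.doubling} assigns to $\phi_n$. The nested compact sets $\beta_0\circ\dots\circ\beta_n(\overline{B^p(\rho)})$ shrink to a point $t\in B^p(\delta)$. Since
$$f^n\circ\phi_0\circ\beta_0\circ\dots\circ\beta_{n-1}=\phi_n,$$
the point $f^n(\phi_0(t))$ lies in $\phi_n(\beta_n(\overline{B^p(\rho)}))$, and so it is regular. Thus $\phi_0(t)\in K$. Different sequences of choices give different points $t$, and $\phi_0$ is injective on $B^p(\delta)$.
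\end{proof}

\section{Robust equality of the Julia sets}\label{s.julia}

The following lemma is Brody's argument. We include it to fix the constants.

\begin{lemma}\label{l.brody}
If $\theta:\DD\to\PP^k$ is holomorphic and $\|\theta'(0)\|>2\rho$, then $\theta(\DD)$ contains the image of a $1$-disc of size $\rho$.
\end{lemma}

\begin{proof}
After shrinking the disc slightly, we may assume that $\theta$ is holomorphic near $\overline\DD$. Let $t_0$ maximize $(1-|t|)\|\theta'(t)\|$, and put $\lambda=\|\theta'(t_0)\|$. Then $(1-|t_0|)\lambda\ge2\rho$. For $|t|<\rho$ we have $|t/\lambda|\le(1-|t_0|)/2$, so $\|\theta'(t_0+t/\lambda)\|\le2\lambda$ by maximality. Hence $\phi(t)=\theta(t_0+t/\lambda)$ is a $1$-disc of size $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{m.julia}]
Let $F$ be admissible and $f=[F]$. By Lemma~\ref{l.brody} and Corollaries~\ref{c.K} and \ref{c.meets}, every holomorphic map $\theta:\DD\to\PP^k\setminus J^*$ satisfies $\|\theta'(0)\|\le2\rho$.

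Let $x_U\notin J^*$, and choose $s>0$ so that $\chi_U(B(2s))$ is disjoint from $J^*$. All the forward images of this set are also disjoint from $J^*$. For $z\in B(s)$ and a unit vector $e$, apply the above bound to $\theta(t)=f^n(\chi_U(z+ste))$. We find that
$$\|D(f^n\circ\chi_U)\|\le 2\rho/s\quad\text{on } B(s),\quad\text{for all } n.$$
So $x_U$ belongs to the Fatou set. This proves $J=J^*$.

Let $\cU_d$ be the interior of $\{f\in\cH_d: J=J^*\}$. Given $b$, choose $m$ as in Proposition~\ref{p.admissible}. The admissible $F$ form an open set, whose projection to $\cH_d$ is open and hence contained in $\cU_d$. Therefore $\vol(\cH_d\setminus\cU_d)=O(d^{-b})$.
\end{proof}

\section{Invariant subvarieties}\label{s.subvar}

\subsection{Distinct discs have distinct images}
If a $p$-disc $\phi$ has regular center, then $f\circ\phi$ is an immersion at $0$. It thus parametrizes a germ of $p$-dimensional submanifold.

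\begin{proposition}\label{p.notangency}
Let $b>0$. If $\vep$ is small enough in terms of $k$ and $b$, there are closed sets $\cB_d\subset\cP_d^{k+1}$, of probability $O(d^{-b})$, with the following property. Let $F\notin\cB_d$ satisfy {\rm (T1)}, and let $1\le p\le k-1$. Suppose that $\phi$ and $\phi'$ are $p$-discs of size $\delta$ with regular centers, and that $f\circ\phi$ and $f\circ\phi'$ parametrize the same germ at $t=0$. Then $\phi(0)=\phi'(0)$.
\end{proposition}

\begin{proof}
It is enough to treat one value of $p$. Fix an integer $r\ge b+6(k+1)^2$. Let $n=\binom{r+p}{p}\ge r+1$ be the number of monomials of degree at most $r$ in $p$ variables. In this proof, the exponents $C$ in expressions $\Lambda^C$ depend only on $k$ and $r$. Multiplicative constants are absorbed into powers of $\Lambda$, as $d$ is large.

Suppose that $F$ satisfies (T1), and that $\phi,\phi'$ are as in the statement but have distinct centers $x,x'$. We show that $F$ belongs to one of finitely many closed sets, and then we estimate their probability.

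\medskip
\noindent\emph{Step 1: an approximate equation.}
By Lemma~\ref{l.growth}, the common germ $\Gamma$ is parametrized by a $p$-disc $\chi_V\circ\psi_1$ of size $\rho$, where $V$ is adapted. By \eqref{e.flat}, $\|D\psi_1-\iota\|\le1/2$ on $B^p(\rho/32)$. So the map formed by the first $p$ components of $\psi_1$ has a holomorphic inverse on $B^p(\rho/64)$. In the chart $\chi_V$, the germ $\Gamma$ therefore satisfies an equation
$$z_k=\xi(z_1,\dots,z_p),$$
where $\xi$ is holomorphic and bounded by $1$ on $B^p(\rho/64)$. Let $P$ be the Taylor polynomial of $\xi$ of order $r$. Its coefficients are at most $\Lambda^C$. Put $R(z)=z_k-P(z_1,\dots,z_p)$.

Let $U$ be adapted to $\phi=\chi_U\circ\psi$, and define $H$ and $h$ by \eqref{e.h}. Put $\tilde\psi(s)=\sqrt d\,\psi(s/\sqrt d)$. Since $h\circ\tilde\psi$ parametrizes $\Gamma$, the function $R\circ h\circ\tilde\psi$ vanishes to order $r+1$ at $0$. By \eqref{e.flat},
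$$|\tilde\psi(s)-\iota s|\le4\Lambda^3/\sqrt d\qquad\text{on } B^p(\Lambda^{-2}).$$
By Lemma~\ref{l.regular}(a) and Cauchy's estimate, $R\circ h$ is $\Lambda^C$-Lipschitz on $B(1/(2\Lambda))$. Hence
\begin{equation}\label{e.approx}
|R\circ h\circ\iota-R\circ h\circ\tilde\psi|\le\Lambda^C/\sqrt d\qquad\text{on } B^p(\Lambda^{-2}).
\end{equation}
The same holds for $\phi'$ and an adapted $U'$, with the same $V$ and $P$. Moreover $f(x)=f(x')$ and $x\ne x'$, so Lemma~\ref{l.regular}(c) gives $\dist(x,x')\ge\Lambda^{-4}/(2\sqrt d)$.

\medskip
\noindent\emph{Step 2: discretization.}
Replace $U,U',V$ by nearest elements $\hat U,\hat U',\hat V$ of $\cN$. Replace $P$ by a nearest polynomial $\hat P$ of degree at most $r$ with coefficients in $d^{-1/2}\mathbb Z[i]$. Then
\begin{equation}\label{e.data}
\dist(x_{\hat U},x_{\hat U'})\ge\Lambda^{-5}/\sqrt d,\qquad\text{and the coefficients of $\hat P$ are at most }\Lambda^C.
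\end{equation}
Let $\hat H=\hat V^{-1}G_{\hat U}$, and consider the function
$$\zeta=\Big(\hat H_k-\hat H_0\,\hat P\big(\hat H_1/\hat H_0,\dots,\hat H_p/\hat H_0\big)\Big)\circ\iota .$$
Define $\hat H'$ and $\zeta'$ in the same way, using $\hat U'$.

By Lemma~\ref{l.bounds}(c), $\|\hat H-H\|\le Cd^{\vep-1}$ on $B(1)$. In particular $|\hat H_0|\ge1/(2\Lambda)$ on $B(1/\Lambda)$. Together with \eqref{e.approx}, this shows that on $B^p(\Lambda^{-2})$ the function $\zeta$ is within $\Lambda^C/\sqrt d$ of
$$(\hat H_0\circ\iota)\cdot(R\circ h\circ\tilde\psi),$$
which vanishes to order $r+1$ at $0$. The same applies to $\zeta'$. By Cauchy's estimates,
\begin{equation}\label{e.event}
\begin{gathered}
|\hat H_0(0)|\ge1/(2\Lambda),\qquad |\hat H'_0(0)|\ge1/(2\Lambda),\qquad\text{and}\\
\text{the Taylor coefficients of $\zeta$ and $\zeta'$ of order $\le r$ are at most }\Lambda^C/\sqrt d .
\end{gathered}
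\end{equation}
For fixed $(\hat U,\hat U',\hat V,\hat P)$, condition \eqref{e.event} defines a closed set of maps $F$. Let $\cB_d$ be the union of these sets over the finitely many quadruples that satisfy \eqref{e.data}. We have shown that $F\in\cB_d$.

\medskip
\noindent\emph{Step 3: the probability.}
Fix a quadruple. The components of $\hat V^{-1}F$ are independent standard Gaussian vectors in $\cP_d$. Condition on all of them except the last one, which we call $S$. Since $p<k$, this fixes the terms subtracted in $\zeta$ and $\zeta'$. The $2n$ coefficients in \eqref{e.event} are then, up to a fixed translation, Taylor coefficients of $S_{\hat U}$ and $S_{\hat U'}$.

By \eqref{e.data} and Lemma~\ref{l.interp}, their joint density on $\CC^{2n}$ is at most $\Lambda^C$. Hence \eqref{e.event} has probability at most $\Lambda^Cd^{-2n}$. There are at most $\Lambda^Cd^{\,n}$ choices for $\hat P$, and $O(d^{6(k+1)^2})$ choices for the three matrices. Therefore
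$$\operatorname{Prob}(\cB_d)\le\Lambda^C d^{\,6(k+1)^2-n}\le\Lambda^Cd^{-b-1}.$$
The exponent $C$ does not depend on $\vep$. It suffices to take $\vep$ so small that $\Lambda^C\le d$.
\end{proof}

\subsection{The counting argument}

\begin{proof}[Proof of Theorem~\ref{m.subvar}]
Given $b$, choose $\vep$ as in Proposition~\ref{p.notangency}, and then $m$ as in Proposition~\ref{p.admissible}. The admissible maps $F\notin\cB_d$ form an open set of probability $1-O(d^{-b})$. We prove the conclusion for $f=[F]$ with $F$ in this set. The theorem follows by taking for $\cU_d$ the interior of the set of maps that satisfy the conclusions of both Theorems~\ref{m.julia} and \ref{m.subvar}.

Suppose that $X_0\ne\PP^k$ is an algebraic set of positive dimension with $f(X_0)\subset X_0$.

\medskip
\noindent{\bf Claim.} {\it There are $1\le p\le k-1$ and an algebraic set $X$ of pure dimension $p$, with $f(X)\subset X$, that contains the image of a $p$-disc of size $\rho$.}

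\medskip
\noindent\emph{Proof of the claim.}
Let $\nu$ be the normalization of an irreducible curve in $X_0$. The area of $f^n\circ\nu$ is $d^n$ times that of $\nu$, so the derivatives of these maps are unbounded. By Lemma~\ref{l.brody}, $X_0$ contains the image of a $1$-disc of size $\rho$. By Corollary~\ref{c.meets}, $X_0\cap K$ is infinite.

The Zariski closure of $X_0\cap K$ is forward invariant, and its dimension $p$ satisfies $1\le p\le k-1$. Let $X$ be the union of its $p$-dimensional components. Since $f$ is finite, $f(X)\subset X$. The set $X\cap K$ is Zariski dense in $X$, so it contains a smooth point $x$ of $X$. Near $x$, the set $X$ is parametrized by a $p$-disc of small size centered at $x$. All the iterates of $x$ are regular, so repeated use of Lemma~\ref{l.growth} produces a $p$-disc of size $\rho$ in $X$. This proves the claim.

\medskip
Consider the $p$-discs of size $\rho$ with image in $X$. Say that two of them, $\phi$ and $\phi'$, \emph{overlap} if there are $t,t'\in B^p(\delta)$ such that $\phi$ near $t$ and $\phi'$ near $t'$ parametrize the same germ.

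By Lemma~\ref{l.recenter}, each $\phi(B^p(\delta))$ is a $p$-dimensional submanifold of volume at least $c\delta^{2p}$. If two discs do not overlap, then these submanifolds meet in a set of zero $2p$-dimensional volume. Since $X$ has finite volume, there is a family $\phi_1,\dots,\phi_N$ of pairwise non-overlapping discs of largest possible cardinality. By the claim, $N\ge1$.

Let $\alpha_{a,1},\alpha_{a,2}$ be the maps that Proposition~\ref{p.doubling} assigns to $\phi_a$. The $2N$ discs $f\circ\phi_a\circ\alpha_{a,i}$ have size $\rho$ and lie in $X$. By maximality, two of them, with indices $(a,i)\neq(a',i')$, overlap at some parameters $t,t'$. Put
$$s=\alpha_{a,i}(t),\qquad s'=\alpha_{a',i'}(t').$$
These points belong to $B^p(\delta)$, and $\phi_a(s)$ and $\phi_{a'}(s')$ are regular. Recenter $\phi_a$ at $s$ and $\phi_{a'}$ at $s'$ by Lemma~\ref{l.recenter}. Proposition~\ref{p.notangency} then gives $\phi_a(s)=\phi_{a'}(s')$.

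The map $f$ is a local biholomorphism at this point. So $\phi_a$ near $s$ and $\phi_{a'}$ near $s'$ parametrize the same germ, which forces $a=a'$. As $\phi_a$ is injective on $B^p(\delta)$, we get $s=s'$. By Proposition~\ref{p.doubling}(a), $i=i'$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.main}]
Item (a) follows from (F2). By Theorem~\ref{m.subvar}, the set $\cE$ of (F3) is finite. If an open set $W$ meets $J=J^*$, then $\mu(W)>0$. So every $a\notin\cE$ has an iterated preimage in $W$. This proves (b), since $J$ is closed and invariant.

If moreover $f(\overline W)\subset W$, then $W$ is dense by (b). Hence $\PP^k=f(\overline W)\subset W$, which proves (c). Finally, the Zariski closure of an infinite orbit is infinite and forward invariant, so it equals $\PP^k$.
\end{proof}

\section{Examples}\label{s.examples}

\begin{proof}[Proof of Theorem~\ref{m.example}]
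Write $G=(G_0,\dots,G_k)$ for $G_U$ when $U$ is the identity. Consider the event
$$|G_0(0)|\ge1,\qquad |G_j(0)|\le d^{-2},\qquad|\partial_iG_j(0)|\le d^{-1}\qquad(1\le i,j\le k).$$
These coefficients are independent standard Gaussians. The event therefore has probability at least $c\,d^{-4k-2k^2}$.

Take $b>2k(k+2)$ in Proposition~\ref{p.admissible} and in Theorems~\ref{m.julia} and \ref{m.subvar}. After halving $c$, the same lower bound holds if we also require that $F$ satisfies (T1) and that $[F]\in\cU_d$.

For such $F$, let $s=d^{-3/4}$. By Lemma~\ref{l.bounds}(a), on $B(s)$ we have
$$|G_0|\ge 1/2,\qquad |G_j|\le d^{-2}+\sqrt k\,d^{-1}s+Cd^\vep s^2\quad(1\le j\le k).$$
In the coordinate $w$, used in both the source and the target, $f$ is the map
$$w\mapsto\sqrt d\,(G_1,\dots,G_k)/G_0 .$$
Its modulus on $B(s)$ is at most $Cs\,(d^{-3/4}+d^{-1/2}+d^{\vep-1/4})\le s/10$. By Cauchy's estimate it is a contraction of $\overline{B(s/2)}$, so $f$ has an attracting fixed point.

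Having an attracting fixed point is an open condition, and it implies $J\ne\PP^k$. By Corollary~\ref{c.main}(b), $J=J^*$ is nowhere dense.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{l.interp}}

Let $\mathcal L$ be the linear map that sends $S\in\cP_d$ to the Taylor coefficients in question, so that $\Sigma=\mathcal L\mathcal L^*$. For each $U$, the polynomials $S$ for which $S_U$ is a monomial $w^\beta$ are pairwise orthogonal, and
\begin{equation}\label{e.mono}
\|S\|^2=\frac{d^{|\beta|}\,(d-|\beta|)!\,\beta!}{d!}.
\end{equation}
This number is at least $1$. So each coefficient has variance at most $1$, and $\Sigma\le C$.

For the lower bound it is enough to construct a right inverse of $\mathcal L$ of norm at most $C\kappa^{-C}$. By linearity and symmetry, this reduces to the following problem. Assume that $U_1$ is the identity, and let $Q(w)$ be a polynomial of degree at most $r$ with coefficients bounded by $1$. We must find $S$, with $\|S\|\le C\kappa^{-C}$, that vanishes to order $r+1$ at $x_{U_2},\dots,x_{U_m}$ and satisfies $S_{U_1}=Q+O(|w|^{r+1})$.

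For $j\ge2$, represent $x_{U_j}$ by a unit vector $(a_j,z_j)\in\CC\times\CC^k$. Then
$$|z_j|=\sin\dist(x_{U_1},x_{U_j})\ge\kappa/(2\sqrt d).$$
Write $Z=(Z_0,Z')$. The linear form $Z_0-a_j\langle Z',z_j\rangle/|z_j|^2$ vanishes at $x_{U_j}$. At $Z=(1,w/\sqrt d)$ it equals an affine function $\ell_j(w)$, with $\ell_j(0)=1$, whose linear part has norm at most $2/\kappa$.

Let $\ell=\prod_{j\ge2}\ell_j^{\,r+1}$, and let $Q_1$ be the Taylor polynomial of order $r$ of $Q/\ell$. The polynomial $Q_1\ell$ has degree at most $m(r+1)$ and coefficients at most $C\kappa^{-C}$. It agrees with $Q$ up to order $r$.

For $d\ge m(r+1)$, let $S\in\cP_d$ be the polynomial with $S_{U_1}=Q_1\ell$. It is divisible by the $(r+1)$-th power of each of the above linear forms, so it has the required zeros. For $|\beta|\le m(r+1)$, the quantity \eqref{e.mono} is bounded independently of $d$. Hence $\|S\|\le C\kappa^{-C}$. \qed

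\end{document}
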